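\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\title[Classification of operators by measure classes]{Corners of $\Sigma^*$-algebras and the classification of operators by measure classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{note}[thm]{Note}
\newtheorem{notation}[thm]{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\begin{abstract}
The spectral theorem classifies normal operators up to unitary equivalence by measure classes. We prove that no Borel assignment of measure classes classifies all bounded operators on a separable Hilbert space. This answers, in the sense of Borel reducibility, the question of Ding and Gao whether there is a spectral theory for all bounded operators. More generally, the representations of a separable $C^*$-algebra can be classified by measure classes if and only if the algebra is of type I. The proof combines restriction to corners of $\Sigma^*$-algebras with a fourth moment inequality for functions on a labelled tree.
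\end{abstract}

\maketitle

\section{Introduction}

A normal operator on a separable Hilbert space is determined up to unitary equivalence by a sequence of measure classes, and these can be computed from the operator in a Borel way. Ding and Gao \cite{DG} asked whether there is a spectral theory for all bounded operators, and placed the question in the setting of Borel reducibility. We take it in the following form: is unitary equivalence of bounded operators Borel reducible to unitary equivalence of self-adjoint operators? The reduction may be any Borel map. It need not be linear, respect direct sums, or have any relation to the spectrum. The usual methods for proving non-classification do not separate these two relations (see Note~\ref{earlier}), and to the best of our knowledge the question has remained open.

Our main goal is to show that the answer is no. We construct a probability measure on the set of contractions for which every unitary equivalence class is null, while every Borel invariant with values in measure classes is almost surely constant. The same holds for the representations of any separable $C^*$-algebra that is not of type I. So classifiability of representations by measure classes characterizes type I.

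To pass between algebras we restrict representations to corners, in the language of Bearden's work on $\Sigma^*$-Morita equivalence \cite{Bear}. He showed that a $\Sigma^*$-algebra (a $C^*$-algebra closed under weak limits of sequences) has the same representation theory as its $\sigma$-full corners. The useful point for us is that sequential limits preserve Borel measurability, so that restriction to a corner yields Borel reductions. The $\Sigma^*$-algebra generated by a separable type I algebra has a full commutative corner. In the remaining case Glimm's theorem supplies a corner generated by the CAR algebra. Most of the new work is then a construction on the CAR algebra.

Section~2 contains background and a discussion of earlier results. In Section~3 we obtain Borel reductions from corners. In Section~4 we define a family of states on the CAR algebra, indexed by labellings of a tree. Section~5 proves a fourth moment inequality for functions of the labelling that are invariant under automorphisms of the tree. This is used in Section~6 to show that measure classes cannot distinguish our states. The main theorem and its consequences for operators and groups are in Section~7.

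\section{Background}

Throughout, $\Hil$ is a separable infinite-dimensional Hilbert space, and $B(\Hil)$ has the Borel structure generated by the matrix coefficients. We write $\cong$ for unitary equivalence.

\subsection{Borel reducibility and measure classes}

A general reference is \cite{Gao}. Let $E$ and $F$ be equivalence relations on standard Borel spaces. A Borel map $\theta$ between these spaces is a \emph{homomorphism} if $x\,E\,y$ implies $\theta(x)\,F\,\theta(y)$, and a \emph{reduction} if the converse also holds.

Let $Z=\{0,1\}^\N$ and let $\Prob(Z)$ be the space of Borel probability measures on $Z$. For two measures, $m\sim m'$ means that they have the same null sets. This is a Borel relation on $\Prob(Z)$, called \emph{measure equivalence}. Any other uncountable standard Borel space could be used in place of $Z$. The norm of a measure is its total variation norm.

The multiplicity theory of Hahn and Hellinger has the following well-known Borel form.

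\begin{thm}\label{HH}
Unitary equivalence of normal operators on $\Hil$ is Borel reducible to measure equivalence.
\end{thm}

For completeness we recall a reduction. Fix an orthonormal basis $(e_l)_{l\geq1}$. Given a normal operator, project $e_l$ onto the orthogonal complement of the reducing subspace generated by $e_1,\dots,e_{l-1}$, and let $m_l$ be the spectral measure of the resulting vector. The operator is unitarily equivalent to multiplication by the coordinate on $\bigoplus_l L^2(\C,m_l)$. The measure
\[
\nu_r=\sum_{l_1<\dots<l_r}2^{-l_1-\dots-l_r}\,m_{l_1}\wedge\dots\wedge m_{l_r}
\]
represents the spectral measure class on the set where the multiplicity is at least $r$. So the class of the normalization of $\sum_{r\geq1}\nu_r\otimes\delta_r$ on $\C\times\N$ is a complete invariant. All the operations used are Borel.

\subsection{Representations and $\Sigma^*$-algebras}

We refer to \cite{Dix,Ped} for representation theory. For a separable $C^*$-algebra $A$, let $\Rep(A)$ be the standard Borel space of nondegenerate representations of $A$ on $\Hil$. A representation and its normal extension to $A^{**}$ are denoted by the same letter.

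For a state $\varphi$, let $\rho_\varphi$ be the direct sum of countably infinitely many copies of its GNS representation. Applying the Gram--Schmidt process to the vectors given by a fixed dense sequence in $A$, we may regard $\varphi\mapsto\rho_\varphi$ as a Borel map into $\Rep(A)$. Two states $\varphi$ and $\psi$ are \emph{quasi-equivalent} if each is normal in the GNS representation of the other. This holds exactly when $\rho_\varphi\cong\rho_\psi$.

As in \cite{Bear}, the \emph{Davies--Baire envelope} $\Sigma(A)$ is the smallest subset of $A^{**}$ that contains $A$ and is closed under weak* limits of sequences. It is a $C^*$-algebra \cite{Dav}. For separable $A$ it contains $1$, the open and closed projections, and the spectral projections of its self-adjoint elements.

Let $\U$ be the CAR algebra. A positive element of a $C^*$-algebra is \emph{abelian} if the hereditary subalgebra it generates is commutative. We use the following form of Glimm's results \cite{Gl} (see \cite[6.1.1 and 6.7.3]{Ped}).

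\begin{thm}\label{Glimm}
Let $A$ be a separable $C^*$-algebra.
\begin{enumerate}
\item[$\mathrm{(1)}$] If $A$ is of type I, every nonzero quotient of $A$ contains a nonzero abelian element.
\item[$\mathrm{(2)}$] Otherwise $A$ has a quotient $A_0$, with a $C^*$-subalgebra $B\subseteq A_0$ and a closed projection $q\in A_0^{**}$ commuting with $B$, such that $qA_0q=qB$ is isomorphic to $\U$.
\end{enumerate}
\end{thm}

\begin{note}\label{earlier}
Glimm \cite{Gl} showed that, outside type I, irreducible representations cannot be classified by points of a standard Borel space. Kerr, Li and Pichot \cite{KLP} and Farah \cite{Far}, extending work of Hjorth on groups, showed that they cannot be classified by countable structures. Farah did so by embedding the relation of equality modulo $\ell^2$. These obstructions are already present for self-adjoint operators, by the work of Kechris and Sofronidis \cite{KS} and Kakutani \cite{Kak}. Unitary equivalence of arbitrary operators is moreover a Borel relation \cite{HT,DG}, so it cannot be separated from the self-adjoint case on that ground.

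Thomas \cite{Th} compared the unitary duals of countable groups. Recently Lupini \cite{Lup} proved that the spectra of separable nuclear $C^*$-algebras not of type I are all Borel-definably isomorphic, and found an exact algebra whose spectrum has no Borel-definable injection into that of $\U$. Those results compare irreducible representations of different algebras. Here the target is measure equivalence, to which every countable Borel equivalence relation reduces (put an atomic measure on each class).
\end{note}

\section{Corners of the Davies--Baire envelope}

In this section $A$ is a separable $C^*$-algebra.

\begin{lemma}\label{borel}
For each $b\in\Sigma(A)$, the map $\pi\mapsto\pi(b)$ from $\Rep(A)$ to $B(\Hil)$ is Borel.
\end{lemma}

\proof
The set of $b\in A^{**}$ for which all the functions $\pi\mapsto\langle\pi(b)\xi,\eta\rangle$ are Borel contains $A$ and is closed under weak* limits of sequences.
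\endproof

For a projection $p\in\Sigma(A)$, the bimodule $\Sigma(A)p$ links the corner $p\Sigma(A)p$ to the sequentially closed ideal generated by $p$. The next lemma is the part of the resulting equivalence of representations that we need (cf.\ \cite[Proposition~5.6 and Theorem~6.2]{Bear}; the construction is Rieffel's induction \cite{Rie}). Say that a representation $\pi$ on $\Hil_\pi$ is \emph{generated by $p$} if $\pi(A)\pi(p)\Hil_\pi$ is total in $\Hil_\pi$.

\begin{lemma}\label{corner}
Let $\pi$ and $\rho$ be generated by $p$. Then $\pi\cong\rho$ if and only if there is a unitary $V:\pi(p)\Hil_\pi\to\rho(p)\Hil_\rho$ that intertwines $\pi(pap)$ and $\rho(pap)$ for all $a\in A$.
\end{lemma}

\proof
A unitary intertwining $\pi$ and $\rho$ also intertwines their normal extensions, so it restricts to such a $V$. Conversely, for $\xi,\eta\in\pi(p)\Hil_\pi$ and $a,b\in A$,
\[
\langle\pi(a)\xi,\pi(b)\eta\rangle=\langle\pi(pb^*ap)\xi,\eta\rangle=\langle\rho(a)V\xi,\rho(b)V\eta\rangle.
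\]
Hence $\pi(a)\xi\mapsto\rho(a)V\xi$ extends to a unitary intertwining $\pi$ and $\rho$.
\endproof

The following is a version of the classical multiplicity theory for type I algebras (cf.\ \cite{Dav} and \cite[Section~6.3]{Ped}).

\begin{prop}\label{typeI}
If $A$ is of type I, there is $h\in\Sigma(A)$ with $0\leq h\leq2$ such that, for $\pi,\rho\in\Rep(A)$, we have $\pi\cong\rho$ if and only if $\pi(h)\cong\rho(h)$.
\end{prop}

\proof
By Theorem~\ref{Glimm}~(1) and separability, $A$ has a composition series $(I_\alpha)$ of countable length in which $I_{\alpha+1}/I_\alpha$ is the ideal generated by an abelian element of $A/I_\alpha$. Lift this element to a positive $a_\alpha\in I_{\alpha+1}$. Let $z_\alpha$ be the open central projection of $I_\alpha$, and let $p_\alpha$ be the support projection of $a_\alpha(1-z_\alpha)$. Then $p_\alpha\in\Sigma(A)$, the algebra $p_\alpha A^{**}p_\alpha$ is commutative, and $p_\alpha$ has central support $z_{\alpha+1}-z_\alpha$. So $p=\sum_\alpha p_\alpha$ belongs to $\Sigma(A)$, has central support $1$, and has a commutative corner. In particular, every nondegenerate representation is generated by $p$.

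Let $(q_l)_{l\geq1}$ list the projections $1_{(r,\infty)}(pap)$, where $r>0$ is rational and $a$ runs through a countable dense subset of $A_+$. These are commuting subprojections of $p$. Put $h=p+\sum_l3^{-l}q_l$. Then $p$ and all the $q_l$ are continuous functions of $h$. A unitary intertwining $\pi(h)$ and $\rho(h)$ therefore intertwines the images of $p$ and of the $q_l$, and hence those of $pap$ for every $a\in A$. Lemma~\ref{corner} gives $\pi\cong\rho$. The other implication is clear.
\endproof

\begin{prop}\label{transfer}
If $A$ is not of type I, then quasi-equivalence of states on $\U$ is Borel reducible to unitary equivalence on $\Rep(A)$.
\end{prop}

\proof
We may replace $A$ by a quotient. So take $B$ and $q$ as in Theorem~\ref{Glimm}~(2), and identify $qAq$ with $\U$. Its unit is $q$, since it is weak*-dense in $qA^{**}q$. For a state $\varphi$ on $\U$ put $\tilde\varphi(a)=\varphi(qaq)$. This is a state on $A$, because $q$ lifts to a positive contraction in $B$. The map $\varphi\mapsto\tilde\varphi$ is weak*-continuous.

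The state $\tilde\varphi$ vanishes on the hereditary subalgebra of $A$ with open projection $1-q$. So its GNS vector $\xi$ is fixed by $q$, and $\rho_{\tilde\varphi}$ is generated by $q$. In the GNS space, the range of $q$ is the closure of $qAq\xi$, and $\langle qaq\xi,\xi\rangle=\varphi(qaq)$. Thus $\U$ acts on the range of $\rho_{\tilde\varphi}(q)$ as $\rho_\varphi$. By Lemma~\ref{corner}, $\rho_{\tilde\varphi}\cong\rho_{\tilde\psi}$ if and only if $\rho_\varphi\cong\rho_\psi$.
\endproof

\section{A family of states on the CAR algebra}

\begin{notation}\label{params}
For $j\geq0$ define integers
\[
k_j=2^{j+1},\qquad C_j=2(k_j+1)(48k_j)^{k_j/2},\qquad N_j=C_{j+1}^{4k_j}.
\]
Let $T$ be the rooted tree in which every vertex at level $j$ has $N_j$ children. The root has level $0$. Write $|v|$ for the level of $v$ and $T_j$ for the set of vertices at level $j$. Let $\lambda$ be the uniform probability measure on the space of infinite branches $b=(b_0,b_1,\dots)$. Choose powers of two $d_j\geq2^{j+1}|T_j|$, and put
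\[
I=\{(v,i):v\in T,\ 1\leq i\leq d_{|v|}\},\qquad X=\{-1,1\}^I.
\]
Thus $x\in X$ assigns to each vertex a \emph{label} $x(v)\in\{-1,1\}^{d_{|v|}}$. The space $X$ is a compact group under pointwise multiplication, with Haar measure $\mu$. The compact group $\Gamma=\Aut(T)$ of rooted automorphisms acts on $X$ by $(\gamma x)(v)=x(\gamma^{-1}v)$, preserving $\mu$.

For a label $y$, let $w(y)$ be the proportion of its coordinates equal to $-1$. For $g\in X$ put
\[
s_g(b)=\sum_{j\geq0}w(g(b_j)),\qquad D(g)=\int\min(1,s_g)\,d\lambda,
\]
and let $G=\{g\in X:s_g<\infty\ \lambda\text{-a.e.}\}$. This is a subgroup of $X$. It contains the \emph{finitely supported} elements, those with only finitely many coordinates equal to $-1$.
\end{notation}

Identify $\U$ with $\bigotimes_{j\geq0}M_{d_j}$. A label $y\in\{-1,1\}^{d}$ gives a unit vector $\xi_y=d^{-1/2}y$ in $\C^d$, and $\langle\xi_y,\xi_{y'}\rangle=1-2w(yy')$.

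\begin{defn}
For $x\in X$ and a branch $b$, let $\varphi_{x,b}$ be the pure product state on $\U$ given by the vectors $\xi_{x(b_j)}$, $j\geq0$. Put
\[
\varphi_x=\int\varphi_{x,b}\,d\lambda(b).
\]
\end{defn}

The map $x\mapsto\varphi_x$ is weak*-continuous, and $\varphi_{\gamma x}=\varphi_x$ for $\gamma\in\Gamma$.

\begin{lemma}\label{equiv}
For $g\in G$ and $x\in X$, the states $\varphi_{gx}$ and $\varphi_x$ are quasi-equivalent.
\end{lemma}

\proof
Let $\pi_b$ be the GNS representation of $\varphi_{x,b}$, acting on the infinite tensor product with reference vector $\Omega_b=\bigotimes_j\xi_{x(b_j)}$. Form $\pi=\int^\oplus\pi_b\,d\lambda(b)$, with the measurable structure generated by the fields $b\mapsto\pi_b(a)\Omega_b$. The vector $\Omega=(\Omega_b)$ gives the state $\varphi_x$.

A central projection $z$ of $\pi(\U)''$ is decomposable, and almost every fibre of $z$ is $0$ or $1$ because $\pi_b$ is irreducible. So $z\Omega=0$ implies $z=0$. Hence $\pi$ is quasi-equivalent to the GNS representation of $\varphi_x$.

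Now consider the measurable fields
\[
\eta_b^L=\bigotimes_{j\leq L}\xi_{(gx)(b_j)}\otimes\bigotimes_{j>L}\xi_{x(b_j)}.
\]
For $L<L'$ we have $\langle\eta_b^L,\eta_b^{L'}\rangle=\prod_{L<j\leq L'}(1-2w(g(b_j)))$. So $(\eta_b^L)_L$ converges whenever $s_g(b)<\infty$. The limit field is a vector giving the state $\varphi_{gx}$. Thus $\varphi_{gx}$ is normal in the GNS representation of $\varphi_x$. Since $g^2=1$, the roles of $x$ and $gx$ may be exchanged.
\endproof

\begin{lemma}\label{null}
For each $x'\in X$, the state $\varphi_x$ is not quasi-equivalent to $\varphi_{x'}$ for $\mu$-almost every $x$.
\end{lemma}

\proof
Let $p_j$ be the projection, in the $j$th tensor factor, onto the span of $\{\xi_{x'(v)}:v\in T_j\}$. Then $\varphi_{x'}(p_j)=1$, and $p_j$ commutes with the earlier factors. So $p_j\to1$ strongly in the GNS representation of $\varphi_{x'}$, and $\psi(p_j)\to1$ for every state $\psi$ quasi-equivalent to $\varphi_{x'}$.

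The average of the vector states of $\xi_y$ over $y\in\{-1,1\}^d$ is the normalized trace. Hence $\int\varphi_x(p_j)\,d\mu(x)\leq|T_j|/d_j\leq2^{-j-1}$. It follows that $\varphi_x(p_j)\to0$ for almost every $x$.
\endproof

\begin{note}
The following picture is only motivation. The labels at one level are nearly orthogonal vectors, and so the representation tells the branches apart. A measure class that is stable under small changes of the labels retains too little information to single out a branch. A similar gap is familiar from the accessible information of an ensemble of quantum states \cite{JRW}.
\end{note}

\section{A fourth moment inequality for invariant functions}

Functions in this section are real-valued. Say that a space $E$ of functions on a probability space \emph{has constant $c$} if $\|f\|_4\leq c\|f\|_2$ for all $f\in E$. We use Bonami's inequality (\cite{Bon}; see \cite[Chapter~9]{OD}): for every $d$, the polynomials of degree at most $k$ on $\{-1,1\}^d$ have constant $3^{k/2}$. We also need the following standard fact.

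\begin{lemma}\label{tensor}
If $E_1$ and $E_2$ have constants $c_1$ and $c_2$, then their algebraic tensor product has constant $c_1c_2$.
\end{lemma}

\proof
Write $\int_1$ and $\int_2$ for the integrals in the two variables. By the hypotheses and Minkowski's inequality,
\[
\|f\|_4^2\leq c_1^2\Big(\int_2\Big(\int_1f^2\Big)^2\Big)^{1/2}\leq c_1^2\int_1\Big(\int_2f^4\Big)^{1/2}\leq c_1^2c_2^2\|f\|_2^2.\qedhere
\]
\endproof

The next lemma is a moment computation of the kind used for symmetric statistics \cite{DM}. What matters is that the constant in the conclusion does not depend on $c$.

\begin{lemma}\label{symmetric}
Let $E$ be a space of mean-zero functions on a probability space $Y$, with constant $c\geq1$. Let $k\geq1$ and $N\geq\max(k,c^{4k})$. Consider the functions on $Y^N$ of the form
\[
\sum_{r=0}^k\ \sum_{R\subseteq\{1,\dots,N\},\ |R|=r}h_r(y_R),
\]
where $h_0$ is a scalar and $h_r\in E^{\otimes r}$ is symmetric. The space of these functions has constant $2(k+1)(16k)^{k/2}$.
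\end{lemma}

\proof
Fix $1\leq r\leq k$, write $h=h_r$, and let $u=\sum_{|R|=r}h(y_R)$. The summands are orthogonal, so
\[
\|u\|_2^2=\binom Nr\|h\|_2^2\geq(N/r)^r\|h\|_2^2.
\]
Expand $\|u\|_4^4$ as the sum of the integrals of $\prod_{a=1}^4h(y_{R_a})$. Such an integral vanishes if some index lies in exactly one $R_a$. In the remaining terms the union of the $R_a$ has size $s\leq2r$. There are at most $\binom Ns2^{4s}\leq(16N)^s$ terms with a given $s$.

If $s=2r$, each index in the union occurs exactly twice. Integrate $h(y_{R_1})h(y_{R_2})$ over the variables in $R_1\cap R_2$. By the Cauchy--Schwarz inequality the result has $L^2$ norm at most $\|h\|_2^2$. The same holds for $R_3$ and $R_4$, so the term is at most $\|h\|_2^4$. If $s<2r$, H\"older's inequality and Lemma~\ref{tensor} bound the term by $\|h\|_4^4\leq c^{4r}\|h\|_2^4\leq N\|h\|_2^4$. Therefore
\[
\|u\|_4^4\leq\big((16N)^{2r}+2N(16N)^{2r-1}\big)\|h\|_2^4\leq2(16r)^{2r}\|u\|_2^4.
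\]
In particular $\|u\|_4\leq2(16k)^{k/2}\|u\|_2$, and this also holds for $r=0$. The $k+1$ components with different $r$ are orthogonal, so the triangle inequality gives the result.
\endproof

For a finite set $S\subseteq I$, let $\chi_S$ be the product of the coordinate functions indexed by $S$. These characters form an orthonormal basis of $L^2(X,\mu)$. A \emph{polynomial} is a finite linear combination of them.

\begin{defn}
A vertex $v$ is \emph{occupied} by $S$ if $S$ contains a pair $(u,i)$ with $u=v$ or with $u$ a descendant of $v$. The set $S$ is \emph{thin at $v$} if it contains at most $k_{|v|}$ pairs of the form $(v,i)$ and occupies at most $k_{|v|}$ children of $v$.

Let $T^v$ be the subtree consisting of $v$ and its descendants. Let $W_v$ be the space of $\Aut(T^v)$-invariant polynomials in the labels of $T^v$ that involve only characters $\chi_S$ with $S$ thin at every vertex of $T^v$.
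\end{defn}

\begin{prop}\label{moment}
The space $W_v$ has constant $C_{|v|}$.
\end{prop}

\proof
Fix $L$, and let $W_v^L$ consist of the functions in $W_v$ that depend only on labels at levels at most $L$. It suffices to treat these spaces, which we do by downward induction on $j=|v|$. For $j>L$ they consist of constants.

Let $j\leq L$. Identify the subtrees at the $N_j$ children of $v$ with one of them, say $T^u$, and let $Y$ be its space of labellings. The labellings of $T^v$ then form the space $\{-1,1\}^{d_j}\times Y^{N_j}$. Let $E$ be the space of mean-zero functions in $W_u^L$. By induction it has constant $C_{j+1}$.

Given $f\in W_v^L$, group its characters according to their factor in the label of $v$ and their set $R$ of occupied children. The factor at $v$ has degree at most $k_j$, and $|R|\leq k_j$. The automorphism groups of the individual subtrees preserve this grouping. So, for a fixed factor at $v$, the component belonging to $R$ is invariant under each of these groups, and hence lies in $E^{\otimes R}$. Invariance under permutations of the children shows that this component is $h_{|R|}(y_R)$, for a symmetric function $h_{|R|}$ depending on $R$ only through its size.

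Thus $f$ lies in the tensor product of the polynomials of degree at most $k_j$ on $\{-1,1\}^{d_j}$ with the space in Lemma~\ref{symmetric}. That lemma applies because $N_j=C_{j+1}^{4k_j}\geq k_j$. By Bonami's inequality and Lemma~\ref{tensor}, $W_v^L$ has constant
\[
3^{k_j/2}\cdot2(k_j+1)(16k_j)^{k_j/2}=C_j.\qedhere
\]
\endproof

We now deduce that an invariant function concentrated on a small set is moved substantially by a small random perturbation. The passage from moment inequalities to statements of this kind goes back to Kahn, Kalai and Linial \cite{KKL}. Our use of symmetry to rule out dependence on a single subtree is related in spirit to \cite{KLLM}.

\begin{prop}\label{noise}
For each $n\geq1$ there are a probability measure $\sigma_n$ on $X$ and a constant $K_n$ such that $\int D\,d\sigma_n\leq2^{2-n}$, and
\[
\int\langle f(g\,\cdot),f\rangle\,d\sigma_n(g)\leq\tfrac12\|f\|_2^2+K_n^2\|f\|_1\|f\|_2
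\]
for every $\Gamma$-invariant polynomial $f$.
\end{prop}

\proof
For every $j\geq n$, mark each vertex $v\in T_j$ and each pair $(v,i)$ with $v\in T_j$ with probability $2^{-j}$, all independently. Call $(v,i)$ \emph{free} if it is marked, or if $v$ or an ancestor of $v$ is marked. Let $g$ have independent uniform signs at the free coordinates and equal $1$ elsewhere. Let $\sigma_n$ be the law of $g$.

For a fixed branch $b$, the probability that one of its vertices is marked is at most $\sum_{j\geq n}2^{-j}$. If none is marked, $s_g(b)$ is at most the sum over $j$ of the proportion of marked pairs at $b_j$. This sum has expectation $\sum_{j\geq n}2^{-j}$. Hence $\int D\,d\sigma_n\leq2^{2-n}$.

The number $\widehat\sigma_n(S)=\int\chi_S\,d\sigma_n$ is the probability that no element of $S$ is free, so it lies in $[0,1]$. Suppose that $S$ is not thin at a vertex $v$ of level $j\geq n$. For no element of $S$ to be free, more than $k_j$ specified pairs at $v$, or more than $k_j$ specified children of $v$, must be unmarked. So
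\[
\widehat\sigma_n(S)\leq(1-2^{-j-1})^{k_j}\leq e^{-1}<\tfrac12.
\]
Let $\Pi$ be the orthogonal projection onto the closed span of the $\chi_S$ with $S$ thin at all vertices of level at least $n$. By Parseval's identity,
\[
\int\langle f(g\,\cdot),f\rangle\,d\sigma_n(g)=\sum_S\widehat\sigma_n(S)\langle f,\chi_S\rangle^2\leq\tfrac12\|f\|_2^2+\|\Pi f\|_2^2.
\]

The polynomial $\Pi f$ is $\Gamma$-invariant, and in particular invariant under $\Aut(T^v)$ for each $v\in T_n$. So it lies in $P\otimes\bigotimes_{v\in T_n}W_v$, where $P$ is the finite-dimensional space of all functions of the labels at levels less than $n$. By Proposition~\ref{moment} and Lemma~\ref{tensor}, this tensor product has a finite constant $K_n$. Then
\[
\|\Pi f\|_2^2=\langle\Pi f,f\rangle\leq\|\Pi f\|_4\|f\|_{4/3}\leq K_n\|\Pi f\|_2\|f\|_{4/3}.
\]
Hence $\|\Pi f\|_2^2\leq K_n^2\|f\|_{4/3}^2\leq K_n^2\|f\|_1\|f\|_2$, the last step by H\"older's inequality.
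\endproof

\section{Invariant assignments of measure classes}

Let $X$ and $\Gamma$ act on $X\times Z$ through the first coordinate. We begin with a form of the automatic continuity of translation for quasi-invariant measures (cf.\ \cite{HMP}).

\begin{lemma}\label{cont}
Let $\tau$ be a finite positive measure on $X\times Z$ with $g\tau\sim\tau$ for all $g\in G$. For each $\varepsilon>0$ there is $\kappa>0$ such that $\|g\tau-\tau\|\leq\varepsilon$ whenever $g$ is finitely supported and $D(g)\leq\kappa$.
\end{lemma}

\proof
Otherwise there are finitely supported $g_l$ with $D(g_l)\leq2^{-l}$ and $\|g_l\tau-\tau\|>\varepsilon$. If $g$ has a coordinate equal to $-1$ at level $j$, then $D(g)\geq(d_j|T_j|)^{-1}$. So any given coordinate of $g_l$ equals $1$ for all large $l$. Therefore $t\mapsto g^t=\prod_lg_l^{t_l}$ is a continuous homomorphism from $(\mathbb Z/2)^\N$ to $X$.

We have $\sum_l\min(1,s_{g_l})<\infty$ almost everywhere, and each $s_{g_l}$ is finite. So $s_{g^t}\leq\sum_ls_{g_l}<\infty$ almost everywhere, and $g^t\in G$ for all $t$. The measure $\bar\tau=\int g^t\tau\,dt$ is therefore equivalent to $\tau$, and it is invariant under every $g^t$. The action of $(\mathbb Z/2)^\N$ on $L^1(\bar\tau)$ is isometric and strongly continuous, since continuous functions are dense. Applying this to $d\tau/d\bar\tau$ gives $\|g_l\tau-\tau\|\to0$, a contradiction.
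\endproof

\begin{thm}\label{ergodic}
Let $\theta:X\to\Prob(Z)$ be a Borel map such that $\theta(gx)\sim\theta(x)$ and $\theta(\gamma x)\sim\theta(x)$ for all $x\in X$, $g\in G$ and $\gamma\in\Gamma$. Put $\nu=\int\theta(x)\,d\mu(x)$. Then $\theta(x)\sim\nu$ for $\mu$-almost every $x$.
\end{thm}

\proof
Let $m=\int\delta_x\otimes\theta(x)\,d\mu(x)$, a probability measure on $X\times Z$. Since $G$ and $\Gamma$ preserve $\mu$, they preserve the class of $m$. So $m'=\int_\Gamma\gamma m\,d\gamma$ is equivalent to $m$, is $\Gamma$-invariant, and has $Z$-marginal $\nu$. Let $\tau$ be the singular part of $m'$ with respect to $\mu\otimes\nu$. As $\mu\otimes\nu$ is invariant under both groups, $\tau$ is $\Gamma$-invariant and $g\tau\sim\tau$ for all $g\in G$.

We claim that $\tau=0$. Suppose that $c=\|\tau\|>0$. Take $\kappa$ from Lemma~\ref{cont} for $\varepsilon=c/4$. By Proposition~\ref{noise} and Markov's inequality, we may fix $n$ with $\sigma_n\{g:D(g)\leq\kappa\}\geq7/8$.

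Let $\mathscr F_L$ be the finite $\sigma$-algebra on $X\times Z$ generated by the labels at levels at most $L$ and the first $L$ coordinates of $Z$. It is invariant under $X$ and $\Gamma$. The $Z$-marginal of $\tau$ is at most $\nu$, so on $\mathscr F_L$ the measure $\tau$ has a density $F_L$ with respect to $\mu\otimes\nu$. We take $F_L=0$ on null atoms, and put $f_L=\sqrt{F_L}$. Then $\|f_L\|_2^2=c$. For each $z$, the function $f_L(\cdot,z)$ is a $\Gamma$-invariant polynomial with $L^2(\mu)$ norm at most $1$. Since $\tau$ is singular, the martingale $(F_L)$ tends to $0$ almost everywhere with respect to $\mu\otimes\nu$. As $(f_L)$ is bounded in $L^2$, it follows that $\|f_L\|_1\to0$.

Write $f_L^g(x,z)=f_L(gx,z)$. Apply Proposition~\ref{noise} for each $z$ and integrate with respect to $\nu$. This gives
\begin{equation}\label{upper}
\int\langle f_L^g,f_L\rangle\,d\sigma_n(g)\leq\frac c2+K_n^2\|f_L\|_1.
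\end{equation}

For a lower bound, suppose $D(g)\leq\kappa$. Let $g'$ agree with $g$ at levels at most $L$ and equal $1$ elsewhere. Then $g'$ is finitely supported, $D(g')\leq\kappa$, and $f_L^g=f_L^{g'}$. Using $(\sqrt a-\sqrt b)^2\leq|a-b|$, we obtain
\[
\|f_L^g-f_L\|_2^2\leq\|(g'\tau-\tau)|_{\mathscr F_L}\|\leq c/4.
\]
So $\langle f_L^g,f_L\rangle\geq7c/8$. For all other $g$ this inner product is nonnegative. The left side of \eqref{upper} is therefore at least $49c/64$ for every $L$, while the right side tends to $c/2$. This proves the claim.

Thus $m$ has a density with respect to $\mu\otimes\nu$. The set on which it is positive is invariant, up to null sets, under the countable group of finitely supported elements. By Fubini's theorem and Kolmogorov's zero-one law, this set agrees almost everywhere with $X\times Z_0$ for some Borel set $Z_0$. Moreover $\nu(Z_0)=m(X\times Z_0)=1$. Hence $m\sim\mu\otimes\nu$, and uniqueness of disintegration gives $\theta(x)\sim\nu$ for almost every $x$.
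\endproof

\section{A dichotomy for classification by measure classes}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $A$ be a separable $C^*$-algebra.
\begin{enumerate}
\item[$\mathrm{(1)}$] If $A$ is of type I, then unitary equivalence on $\Rep(A)$ is Borel reducible to unitary equivalence of self-adjoint operators, and hence to measure equivalence.
\item[$\mathrm{(2)}$] If $A$ is not of type I, there is a Borel probability measure on $\Rep(A)$ for which every unitary equivalence class is null, and for which every Borel homomorphism to measure equivalence maps a conull set into one class. The same holds for homomorphisms to unitary equivalence of normal operators, or of representations of any separable type I $C^*$-algebra.
\end{enumerate}
In particular, unitary equivalence on $\Rep(A)$ is Borel reducible to measure equivalence if and only if $A$ is of type I.
\end{thm}

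\proof
Part (1) follows from Lemma~\ref{borel}, Proposition~\ref{typeI} and Theorem~\ref{HH}.

For (2), compose $x\mapsto\varphi_x$ with the reduction in Proposition~\ref{transfer}. We get a Borel map $x\mapsto\pi_x$ from $X$ to $\Rep(A)$ such that $\pi_x\cong\pi_{x'}$ exactly when $\varphi_x$ and $\varphi_{x'}$ are quasi-equivalent. Take the image of $\mu$ under this map. Unitary equivalence classes are Borel, being orbits of a Borel action of a Polish group, and they are null by Lemma~\ref{null}.

Let $\Theta:\Rep(A)\to\Prob(Z)$ be a Borel homomorphism. By Lemma~\ref{equiv} and the identity $\varphi_{\gamma x}=\varphi_x$, the map $\theta(x)=\Theta(\pi_x)$ satisfies the hypotheses of Theorem~\ref{ergodic}. So $\{\pi:\Theta(\pi)\sim\nu\}$ is conull for some $\nu$. For the other two targets, compose with the reductions to measure equivalence given by Theorem~\ref{HH} and part (1).

Finally, a reduction cannot map a conull set into one class when all classes in its domain are null.
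\endproof

\begin{cor}\label{operators}
There is a Borel probability measure on the unit ball of $B(\Hil)$ for which every unitary equivalence class is null, and for which every Borel homomorphism to measure equivalence, or to unitary equivalence of normal operators, maps a conull set into one class. In particular, unitary equivalence of bounded operators is not Borel reducible to unitary equivalence of self-adjoint, unitary or normal operators.
\end{cor}

\proof
By Topping's theorem \cite{Top}, $\U$ is generated as a $C^*$-algebra by one element $t$, which we may take to be a contraction. The Borel map $\pi\mapsto\pi(t)$ on $\Rep(\U)$ satisfies $\pi(t)\cong\rho(t)$ if and only if $\pi\c\rho$ holds, where $\c$ denotes unitary equivalence of representations. Take the image under this map of the measure in Theorem~\ref{main}~(2).
\endproof

\begin{cor}
Unitary equivalence of the unitary representations of a countable group on $\Hil$ is Borel reducible to that of $\mathbb Z$ if and only if the group has an abelian subgroup of finite index.
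\end{cor}

\proof
Apply Theorem~\ref{main} to the full group $C^*$-algebra. By Thoma's theorem \cite{Tho}, this algebra is of type I exactly when the group has an abelian subgroup of finite index. Representations of $\mathbb Z$ are given by unitary operators, and in the type I case we may use the invariant $\pi\mapsto e^{i\pi(h)}$, with $h$ as in Proposition~\ref{typeI}.
\endproof

\begin{note}
The representations $\pi_x$ are reducible, and the integration over branches is essential to the proof. We do not decide whether the \emph{irreducible} representations of $\U$, or the irreducible operators on $\Hil$, can be classified by measure classes.
\end{note}

\end{document}
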